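\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\ep}{\varepsilon}
\newcommand{\tc}{\tau_{\mathrm{cov}}}
\newcommand{\tcov}{t_{\mathrm{cov}}}
\DeclareMathOperator{\Ent}{Ent}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{The minimal cover time of sparse graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine how fast a random walk can cover a sparse graph. For every integer $d\ge3$, the least cover time of a connected graph with $n$ vertices and at most $dn/2$ edges is asymptotic to $\frac{d-1}{d-2}\,n\log n$. Random regular graphs are therefore optimal. If the maximal degree is at most $d$, the lower bound holds with high probability from every starting vertex, with an error $O(n\log\log n)$. We also find the optimal constant when the edges may carry arbitrary conductances, for every real average degree $d\ge2$. Conductances give no gain for integers $d\ge4$, while for $d=3$ they lower the constant from $2$ to $7/4$.
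\end{abstract}

\section{Introduction and statement of results}

\subsection{Overview}

The cover time of a graph is the number of steps that a random walk needs in order to visit every vertex. One of the oldest questions about it is how small it can be. A lower bound of order $n\log n$ for graphs with $n$ vertices was proved by Aldous \cite{A89} for the stationary walk. Feige \cite{F95} obtained the bound $(1-o(1))n\log n$ on the expectation from any starting vertex, and the complete graph attains it.

Sparse graphs are expected to be slower, and this is known for some special classes. Among trees the star is the fastest \cite{BW90}, with cover time $(2+o(1))n\log n$. Trees and planar graphs of bounded degree need time of order at least $n(\log n)^2$ \cite{Z89,JS00}. In the opposite direction, Cooper and Frieze \cite{CF05} showed that a random $d$-regular graph is covered in time $(\kappa_d+o(1))n\log n$, where
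\[
\kappa_d:=\frac{d-1}{d-2},\qquad d=3,4,\ldots,
\]
and Hartung and Klippel \cite{HK26} recently proved that the fluctuations are Gumbel, of order $n$.

It is natural to ask whether any graph with as few edges can do better. This is the analogue for cover times of the Alon--Boppana problem for eigenvalues. We believe that for bounded degrees the question goes back to \cite{F95}, but even in that case we know of no published bound with a leading constant above $1$. The purpose of this paper is to answer the question.

Throughout, $G=(V,E)$ is a connected simple graph with $n\ge2$ vertices. For simple random walk $(X_k)$ on $G$ we put
\[
\tc=\min\{k\colon\{X_0,\ldots,X_k\}=V\},\qquad \tcov(G)=\max_{x\in V}\E_x\tc .
\]
Our general results concern walks with conductances, and we begin with their two main consequences for simple random walk.

\begin{theorem}\label{t:degree}
There is an absolute constant $n_0$ with the following property. Let $d\ge3$ be an integer, and let $G$ have $n\ge n_0$ vertices and maximal degree at most $d$. Then for every $x\in V$,
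\[
\pp_x\big(\tc\le\kappa_d\,n(\log n-5\log\log n)\big)\le\e^{-\frac12(\log n)^2}.
\]
If $d\ge4$, it is enough that the average degree be at most $d$.
\end{theorem}

\begin{theorem}\label{t:edges}
Fix an integer $d\ge3$. As $n\to\infty$ with $dn$ even,
\[
\min\big\{\tcov(G)\colon |V|=n,\ |E|\le dn/2\big\}=(\kappa_d+o(1))\,n\log n .
\]
For real $d\in[2,3]$ the minimum is $(2+o(1))n\log n$.
\end{theorem}

The constant has a simple meaning. On the $d$-regular tree, a vertex that is visited at all is visited $\kappa_d$ times on average. On an expander of large girth, $T$ steps of the walk are thus worth about $T/\kappa_d$ independent samples, and the coupon collector needs $n\log n$ samples.

In a $d$-regular graph every vertex has at least as many returns as in the tree. In that special case the bound on $\tcov$ can be extracted from the relation between cover times and the Gaussian free field in \cite{DLP12,D14,Z18}, see Remark \ref{r:cycles}. In general there are two obstacles. First, if only the number of edges is given, there is no such bound vertex by vertex. For instance, a leaf of a star is almost never revisited soon after a visit. Second, a graph may have bottlenecks. The walk can then divide its time between the parts of the graph in proportions that differ from the stationary ones, and a high-probability bound has to allow for all such proportions. Both obstacles will be handled by an electrical inequality that holds for all conductances at once.

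\subsection{Cover times under a resistance assumption}

Given conductances $c\colon E\to(0,\infty)$, set $c_{xy}=0$ if $xy\notin E$, and write
\[
c_x=\sum_yc_{xy},\qquad W(c)=\sum_xc_x,\qquad \pi(x)=\frac{c_x}{W(c)}.
\]
The associated walk moves from $x$ to $y$ with probability $c_{xy}/c_x$, and $\pi$ is its stationary law. We define $\tc$ and $\tcov(G,c)$ as before, and write $R_c(x,S)$ for the effective resistance between a vertex $x$ and a set $S$.

The following assumption depends on a number $\kappa\ge1$, and is a property of the graph alone. It bounds the total conductance needed to bring all vertices within unit resistance of a small set.

\begin{assumption}\label{as:main}
For all conductances $c$ on $G$ and all non-empty $S\subset V$ such that $R_c(x,S)\le1$ for every $x\notin S$, we have
\[
W(c)\ge\kappa n-11|S|.
\]
\end{assumption}

\begin{theorem}\label{t:main}
There is an absolute constant $s_0$ such that, if $G$ satisfies Assumption \ref{as:main}, then for all conductances on $G$ and all $s\ge s_0$,
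\[
\pp_\pi(\tc\le\kappa ns)\le2\exp\left(s-ns^{-3}\e^{-s}\right).
\]
\end{theorem}

\begin{remark}
Any other constant could replace $11$, at the price of changing $s_0$. Some condition on the starting point is needed: on a path with conductances $1,2,4,\ldots$, the walk started at the light end covers in time $O(n)$. Earlier bounds on the lower tail, for times of order $n$, are in \cite{BGM13,DK21}.
\end{remark}

\subsection{Applications to reversible chains on sparse graphs}

A good choice of conductances lowers the largest possible cover time from order $n^3$ to order $n^2$ \cite{DF18}. Our last result describes the effect of conductances on the smallest possible cover time. Let $K\colon[2,\infty)\to(1,2]$ be given by
\[
K(d)=\frac{10-d}{4}\quad\text{for }2\le d\le4,\qquad K(k)=\kappa_k\quad\text{for integers }k\ge4,
\]
with linear interpolation between consecutive integers.

\begin{theorem}\label{t:weighted}
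Let $d\ge2$ be real.
\begin{enumerate}
\item[(i)] If $|E|\le dn/2$, then Assumption \ref{as:main} holds with $\kappa=K(d)$. If the maximal degree of $G$ is at most $3$, then it holds with $\kappa=2$.
\item[(ii)] As $n\to\infty$ with $d$ fixed,
\[
\inf\big\{\tcov(G,c)\colon |V|=n,\ |E|\le dn/2,\ c\in(0,\infty)^E\big\}=(K(d)+o(1))\,n\log n .
\]
\end{enumerate}
\end{theorem}

Holding at a vertex only delays the walk, so part (ii) gives the optimum over all irreducible reversible chains whose transition graph has at most $dn/2$ edges. Note that $K(3)=7/4<\kappa_3$. This value is attained by joining a star to a $4$-regular graph of about the same size. By Theorems \ref{t:edges}, \ref{t:main} and \ref{t:weighted}(i), any gain over $\kappa_3$ requires both unequal conductances and vertices of degree larger than $3$.

A similar competition between stars and regular graphs was studied by Johnson and Walters \cite{JW22} for the average resistance of graphs with unit conductances. See \cite{ST18} for the Alon--Boppana problem with weights.

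Our results leave two points open.

\begin{question}
Can the term $5\log\log n$ in Theorem \ref{t:degree} be replaced by any sequence tending to infinity, if the probability is only required to tend to zero? What is the optimal constant for simple random walk when $d>3$ is not an integer?
\end{question}

\subsection{Outline of the proofs}

To prove Theorem \ref{t:main}, we join every vertex to an extra one, so that an excursion from the extra vertex is a stationary walk of geometric length. A similar device is used in \cite{RSS20}. The stochastic domination of Lupu \cite{L16} and Zhai \cite{Z18} then bounds the Laplace transform of $\tc$ by the probability that a massive free field is positive everywhere.

To estimate this probability is a problem of entropic repulsion, as in \cite{BDZ95}, but on an arbitrary network. Using the chain rule for relative entropy, in the spirit of \cite{RT12}, we find a small set $S$ outside of which the mean of the conditioned field is close to a harmonic function $h$ and exceeds the conditional standard deviation by a factor $\sqrt{2s}$. We know nothing else about $h$, which plays the role of the unknown division of time mentioned above. However, the $h$-transform of the network is another choice of conductances on $G$, and Assumption \ref{as:main} applies to it. These steps occupy Sections \ref{s:field} and \ref{s:main}.

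In Section \ref{s:res} we verify the assumption. Each vertex sends a unit current to $S$. A $2\times2$ Schur complement bounds the conductance of an edge from below in terms of the currents that its two endpoints send through it. Summing suitable consequences of this bound over all edges gives Theorem \ref{t:weighted}(i). The matching upper bounds are built from stars and expanders of large girth.

\subsection{Additional notation and conventions}

The letter $C$ stands for a positive constant that may vary between occurrences. It is absolute except in Section \ref{s:upper}, where it may depend on the construction but not on $n$. The upper tail of the standard normal law is $\bar\Phi$, and relative entropy is $\Ent(\cdot|\cdot)$. We write $W$ and $R$ for $W(c)$ and $R_c$ when $c$ is clear, and put $\En(f)=\sum_{xy\in E}c_{xy}(f_x-f_y)^2$.

The free field pinned at $o\in V$ is the Gaussian vector $\eta$ with $\eta_o=0$ and density proportional to $\e^{-\En(\eta)/2}$. It satisfies $\E(\eta_x-\eta_y)^2=R(x,y)$. Given its values on a set $S\ni o$, the conditional variance of $\eta_x$ is $R(x,S)$.

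\section{Properties of the free field}\label{s:field}

\subsection{Comparison with the random walk}

Run the walk on a network in continuous time, with jump rate one, starting at a vertex $o$. The local time at $x$ is the time spent there divided by $c_x$. Let $\sigma(t)$ be the time at which the local time at $o$ reaches $t$, and let $\ell^t_x$ be the local time at $x$ at that moment. Let $\eta$ be the free field pinned at $o$. By \cite[Theorem 3.1]{Z18}, which is a variant of \cite[Theorem 3]{L16}, the vector $(\sqrt{2\ell^t_x})_{x}$ is stochastically dominated by $(\max\{\eta_x+\sqrt{2t},0\})_{x}$. In particular,
\begin{equation}\label{e:domination}
\pp_o\big(\text{all vertices are visited by time }\sigma(t)\big)\le\pp\big(\eta_x+\sqrt{2t}>0\text{ for all }x\big).
\end{equation}

For $\theta>0$ let $A$ be the $V\times V$ matrix with $A_{xx}=(1+\theta)c_x$ and $A_{xy}=-c_{xy}$ for $x\ne y$. Its quadratic form is
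\[
Q(f)=\En(f)+\theta\sum_xc_xf_x^2 .
\]
Let $\gamma_\theta$ be the centered Gaussian law with covariance $A^{-1}$.

We use two standard consequences of the variational formula for relative entropy. If $\nu(B)=1$, then $\Ent(\nu|\gamma)\ge-\log\gamma(B)$. If $\gamma$ is Gaussian with mean $b_0$ and covariance $\Sigma$, and $\Ent(\nu|\gamma)<\infty$, then $\nu$ has a finite mean $b$, and
\begin{equation}\label{e:mean}
\Ent(\nu|\gamma)\ge\tfrac12(b-b_0)^{T}\Sigma^{-1}(b-b_0).
\end{equation}

\begin{lemma}\label{l:laplace}
For every $\theta>0$ there is a probability measure $\mu$ on $(0,\infty)^V$ such that $D:=\Ent(\mu|\gamma_\theta)$ is finite and
\[
\E_\pi(1+\theta)^{-\tc}\le2\exp\left(-(\sqrt D-1)^2\right).
\]
\end{lemma}

\begin{proof}
Add a vertex $o$, and join it to each $x\in V$ by an edge of conductance $\theta c_x$. On the new network, the free field pinned at $o$ has law $\gamma_\theta$. An excursion from $o$ enters $V$ at a vertex with law $\pi$. At each later step it ends with probability $\theta/(1+\theta)$, and otherwise it moves like the original walk. It therefore covers $V$ with probability $\alpha:=\E_\pi(1+\theta)^{-\tc}$.

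Take $t=1/(\theta W)$, and let $u$ be the constant function $\sqrt{2t}$, so that $Q(u)=2$. The number of excursions up to time $\sigma(t)$ is Poisson with mean one. Let $\gamma^u$ be the translate of $\gamma_\theta$ by $u$, and put $H=-\log\gamma^u((0,\infty)^V)$. By \eqref{e:domination},
\[
\frac\alpha2\le1-\e^{-\alpha}\le\e^{-H}.
\]

Let $\mu$ be $\gamma^u$ conditioned on $(0,\infty)^V$, and let $b$ be its mean. The density of $\gamma^u$ with respect to $\gamma_\theta$ at $\psi$ is $\exp(u^TA\psi-1)$. So $D=H+u^TAb-1$, which is finite. By Cauchy--Schwarz and \eqref{e:mean} we have $u^TAb\le\sqrt{2Q(b)}\le2\sqrt D$. Hence $H\ge(\sqrt D-1)^2$.
\end{proof}

The next consequence of \eqref{e:domination} is needed only for the case $d\le3$ of Theorem \ref{t:edges} and for Remark \ref{r:cycles}.

\begin{lemma}\label{l:sequence}
Consider unit conductances on $G$. Suppose that $\rho>0$ and that the vertices $v_0,\ldots,v_k$ satisfy $R(v_i,\{v_0,\ldots,v_{i-1}\})\ge\rho$ for $1\le i\le k$. Then, as $k\to\infty$ and uniformly in $G$ and $\rho$,
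\[
\tcov(G)\ge(1-o(1))\,W\rho\log k .
\]
\end{lemma}

\begin{proof}
We may assume that $\tcov\le W\rho\log k$. By the commute time identity, $R(x,y)\le2\rho\log k$ for all $x,y$. The theorem of Ding, Lee and Peres \cite{DLP12} states that $\tcov$ and $W(\E\max\eta)^2$ agree up to absolute constants. So $(\E\max\eta)^2\le C\rho\log k$.

Put $r=\rho\sqrt{\log k}$. By Sudakov's minoration, a set of vertices with pairwise resistances at least $r$ has at most $\exp(C\sqrt{\log k})$ elements. Take a maximal such set. Every $v_i$ is within resistance $r$ of one of its elements, and $R$ is a metric. Hence there is a subsequence $u_0,\ldots,u_l$ of $v_0,\ldots,v_k$ with $l\ge k^{1-o(1)}$ and $R(u_0,u_j)\le2r$ for all $j$.

Pin $\eta$ at $u_0$, fix $\ep\in(0,1/2)$, and let $a^2=2(1-\ep)\rho\log k$. Given $\eta_{u_0},\ldots,\eta_{u_{j-1}}$, the variable $\eta_{u_j}$ is Gaussian with variance at least $\rho$. Whatever its conditional mean, the conditional probability that $|\eta_{u_j}|>a$ is at least $\bar\Phi(a/\sqrt\rho)=k^{-1+\ep-o(1)}$. Thus $\max_j|\eta_{u_j}|>a$ with probability $1-o(1)$. By symmetry, $\min_j\eta_{u_j}<-a$ with probability at least $1/3$ for large $k$. By the Gaussian Poincar\'e inequality this minimum has variance at most $2r=o(a^2)$. It is therefore below $-(1-\ep)a$ with probability $1-o(1)$.

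Let $t=(1-\ep)^3\rho\log k$, so that $\sqrt{2t}=(1-\ep)a$. Let $B$ be the event that the walk from $u_0$ covers $G$ by time $\sigma(t)$. By \eqref{e:domination}, $\pp(B)=o(1)$. For $x\ne u_0$, the local time $\ell_x^t$ is a sum of a Poisson number, with mean $t/R(u_0,x)$, of independent exponential variables with mean $R(u_0,x)$. It thus has mean $t$ and variance $2tR(u_0,x)\le Ct^2$. As $\sigma(t)=\sum_xc_x\ell^t_x$, we get $\E\sigma(t)=Wt$ and $\E\sigma(t)^2\le C(Wt)^2$. The mean cover time is the same in discrete and continuous time, so Cauchy--Schwarz gives
\[
\tcov\ge\E[\sigma(t);B^c]\ge Wt\big(1-C\sqrt{\pp(B)}\big).
\]
Since $\ep$ is arbitrary, the lemma follows.
\end{proof}

\subsection{Entropic repulsion outside a small set}

For $S\subset V$ and $U=V\setminus S$, let $g^\theta_S$ be the inverse of the $U\times U$ block of $A$. Let $\mathsf H_Sf$ be the function that equals $f$ on $S$ and satisfies $A\mathsf H_Sf=0$ on $U$. Explicitly,
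\[
(\mathsf H_Sf)_x=\E_x\big[(1+\theta)^{-T_S}f(X_{T_S})\big],
\]
where $T_S$ is the hitting time of $S$, and $\mathsf H_\varnothing=0$. If $S\neq\varnothing$ and $f>0$ on $S$, then $\mathsf H_Sf>0$ on $V$. If $\psi$ has law $\gamma_\theta$ and $x\in U$, then given $\psi|_S$ the variable $\psi_x$ is Gaussian with mean $(\mathsf H_S\psi)_x$ and variance $g^\theta_S(x,x)$.

\begin{lemma}\label{l:repulsion}
Let $\mu$ be a probability measure on $(0,\infty)^V$ with $D=\Ent(\mu|\gamma_\theta)<\infty$ and mean $b$. Let $a>0$ and $\ep=\bar\Phi(a)$. Then there is a non-empty set $S$ with $|S|\le D/\ep$ such that $h=\mathsf H_Sb$ satisfies, for every $x\notin S$,
\[
h_x^2\ge a^2g_S^\theta(x,x)\qquad\text{and}\qquad|b_x-h_x|\le\frac{\sqrt{2\ep}}{a}\,h_x .
\]
\end{lemma}

\begin{proof}
Let $D_S\in[0,D]$ be the relative entropy of the marginals of $\mu$ and $\gamma_\theta$ on $S$. Choose $S$ to maximize $D_S-\ep|S|$. Comparison with the empty set gives $\ep|S|\le D$. Comparison with $S\cup\{x\}$ gives $D_{S\cup\{x\}}-D_S\le\ep$ for every $x\notin S$.

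Fix $x\notin S$, and write $v=g^\theta_S(x,x)$ and $M=(\mathsf H_S\psi)_x$. Under $\mu$, the variable $M$ is non-negative and has mean $h_x$. Let $\nu$ be the conditional law of $\psi_x$ given $\psi|_S$ under $\mu$. The chain rule gives
\[
\E_\mu\Ent\big(\nu\,\big|\,\mathcal N(M,v)\big)=D_{S\cup\{x\}}-D_S\le\ep .
\]
We bound the left side from below in two ways. Since $\nu$ is carried by $(0,\infty)$, and $\bar\Phi$ is convex on $[0,\infty)$,
\[
\bar\Phi(a)=\ep\ge\E_\mu\Big[-\log\Big(1-\bar\Phi\Big(\frac M{\sqrt v}\Big)\Big)\Big]\ge\E_\mu\bar\Phi\Big(\frac M{\sqrt v}\Big)\ge\bar\Phi\Big(\frac{h_x}{\sqrt v}\Big).
\]
So $h_x\ge a\sqrt v>0$. This also shows that $S$ is non-empty. Next, \eqref{e:mean} and Jensen's inequality give
\[
\ep\ge\E_\mu\frac{\big(\E_\mu[\psi_x\mid\psi|_S]-M\big)^2}{2v}\ge\frac{(b_x-h_x)^2}{2v}.
\]
Together with $\sqrt v\le h_x/a$, this is the second claim.
\end{proof}

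\section{The lower tail of the cover time: proof of Theorem \ref{t:main}}\label{s:main}

Assumption \ref{as:main} enters through the following lemma. The $h$-transform in its proof removes the mass and at the same time absorbs the variation of $h$.

\begin{lemma}\label{l:doob}
Let $G$ satisfy Assumption \ref{as:main}, and let $S\ne\varnothing$ and $a>0$. Suppose that $h\colon V\to(0,\infty)$ satisfies $(Ah)_x=0$ and $h_x^2\ge a^2g^\theta_S(x,x)$ for all $x\notin S$. Then
\[
\sum_xc_xh_x^2\ge a^2(\kappa n-11|S|).
\]
\end{lemma}

\begin{proof}
Define conductances on $G$ by $\tilde c_{xy}=c_{xy}h_xh_y/a^2$. For $x\notin S$, the equation $(Ah)_x=0$ gives $\tilde c_x=(1+\theta)c_xh_x^2/a^2$. So the Laplacian of $\tilde c$, restricted to $V\setminus S$, has entries $h_xA_{xy}h_y/a^2$. The diagonal entries of its inverse are the resistances to $S$, and hence
\[
R_{\tilde c}(x,S)=\frac{a^2g^\theta_S(x,x)}{h_x^2}\le1 .
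\]
By Assumption \ref{as:main} and the inequality $2h_xh_y\le h_x^2+h_y^2$,
\[
\kappa n-11|S|\le W(\tilde c)\le\frac1{a^2}\sum_xc_xh_x^2 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
Let $\theta=s^{-3}\e^{-s}$, and take $\mu$ and $D$ from Lemma \ref{l:laplace}. We claim that for $s\ge s_0$,
\begin{equation}\label{e:D}
D\ge\kappa\theta n(s+3).
\end{equation}
Suppose not, and apply Lemma \ref{l:repulsion} with $a^2=2(s+4)$. Then $C^{-1}s^{-1/2}\e^{-s}\le\ep\le\e^{-s}$, and so
\[
|S|\le D/\ep\le C\kappa ns^{-3/2}.
\]
The function $h$ is positive, and $b_x\ge(1-\e^{-s/2})h_x$ for all $x\in V$. By \eqref{e:mean} and Lemma \ref{l:doob},
\[
D\ge\frac12Q(b)\ge\frac\theta2\sum_xc_xb_x^2\ge\kappa\theta n(s+4)(1-\e^{-s/2})^2(1-Cs^{-3/2}).
\]
If $s_0$ is large, the right side exceeds $\kappa\theta n(s+3)$. This contradiction proves \eqref{e:D}.

Since $2\sqrt D\le D/s+s$, we obtain for $s\ge s_0\ge3$ that
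\[
(\sqrt D-1)^2\ge\Big(1-\frac1s\Big)D-s\ge\kappa\theta n(s+1)-s .
\]
Markov's inequality and Lemma \ref{l:laplace} now give
\[
\pp_\pi(\tc\le\kappa ns)\le\e^{\kappa\theta ns}\,\E_\pi(1+\theta)^{-\tc}\le2\e^{s-\kappa\theta n}.
\]
As $\kappa\ge1$, this proves the theorem.
\end{proof}

\section{Resistance inequalities on sparse graphs, and proof of Theorem \ref{t:weighted}}\label{s:res}

Section \ref{s:edge} bounds the conductance of a single edge, and Section \ref{s:first} sums these bounds. Section \ref{s:upper} constructs the optimal networks. In Section \ref{s:second} we complete the proof of Theorem \ref{t:weighted} and deduce Theorems \ref{t:degree} and \ref{t:edges}.

\subsection{Inequalities for a single edge}\label{s:edge}

Let $c$ and $S$ be as in Assumption \ref{as:main}. Let $g=g_S$ be the inverse of the Laplacian restricted to $V\setminus S$, extended by zero to $V\times V$. It is symmetric, and $g(x,\cdot)$ is the voltage of a unit current from $x\notin S$ to $S$. By the maximum principle, $0\le g(x,y)\le g(x,x)$. Put
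\[
r_x=g(x,x)=R(x,S)\le1,\qquad p_{xy}=c_{xy}\big(g(x,x)-g(x,y)\big)\ge0 .
\]
Thus $p_{xy}$ is the part of that current which leaves $x$ through the edge $xy$, and
\begin{equation}\label{e:sum}
\sum_yp_{xy}=1\quad\text{for }x\notin S,\qquad p_{xy}=0\quad\text{for }x\in S .
\end{equation}

When an edge $xy$ is fixed, we abbreviate
\[
c=c_{xy},\qquad m=c\,g(x,y),\qquad p=p_{xy}=cr_x-m,\qquad q=p_{yx}=cr_y-m .
\]

\begin{lemma}\label{l:schur}
For every edge, $m(m+1)\ge c^2r_xr_y$. Equivalently, $m(1-p-q)\ge pq$. Moreover $p+q\le1$, with strict inequality if $pq>0$.
\end{lemma}

\begin{proof}
The two forms are equivalent because $c^2r_xr_y=(m+p)(m+q)$. If an endpoint lies in $S$, both sides vanish. Otherwise, the inverse of the $2\times2$ block of $g$ indexed by $x,y$ is a Schur complement of the restricted Laplacian. Comparing off-diagonal entries, we find
\[
\frac{g(x,y)}{r_xr_y-g(x,y)^2}=c+\sum_{z,w}c_{xz}\,g_{S\cup\{x,y\}}(z,w)\,c_{wy}\ge c .
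\]
So $m\ge c^2r_xr_y-m^2$. If $pq>0$, the second form forces $p+q<1$. If $pq=0$, then $p+q\le1$ by \eqref{e:sum}.
\end{proof}

For $z\in[0,1/2)$ define
\[
\varphi_0(z)=\frac{z(1-z)}{1-2z}=z+\frac{z^2}{1-2z}=\frac14\Big(\frac1{1-2z}-(1-2z)\Big).
\]
This function is increasing and convex, and $k\varphi_0(1/k)=\kappa_k$ for $k\ge3$. Let
\[
\varphi(z)=\begin{cases}\varphi_0(z)&0\le z\le1/3,\\2z&1/3\le z\le1.\end{cases}
\]
Then $\varphi$ is continuous and increasing, and $\varphi(z)=\min\{\varphi_0(z),2z\}$ for $z<1/2$. The two branches correspond to an edge of a regular tree and an edge of a star.

\begin{lemma}\label{l:edge}
For every edge,
\begin{align}
c&\ge\varphi\Big(\frac{p+q}2\Big),\label{e:edge1}\\
2c&\ge\varphi(p)+\varphi(q).\label{e:edge2}
\end{align}
\end{lemma}

\begin{proof}
We may assume $p\ge q$. As $r_x\le1$, we have $c\ge p+m$. If $q=0$, both claims follow from $c\ge p$ and $\varphi(z)\le2z$. So let $q>0$. By Lemma \ref{l:schur},
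\begin{equation}\label{e:c}
c\ge p+\frac{pq}{1-p-q}=\frac{p(1-p)}{1-p-q}.
\end{equation}
With $z=(p+q)/2$ fixed, the right side is concave in $p\in[z,2z]$. Its values at the two ends are $\varphi_0(z)$ and $2z$. This gives \eqref{e:edge1}.

For \eqref{e:edge2}, suppose first that $p\ge1/3$. Then $\varphi(p)=2p$ and $q<2/3$, and \eqref{e:c} gives
\[
2c-\varphi(p)\ge\frac{2pq}{1-p-q}\ge\frac{2q}{2-3q}.
\]
If $q\ge1/3$, this is at least $2q$. If $q\le1/3$, it is at least $\varphi_0(q)$, because $2(1-2q)-(1-q)(2-3q)=q(1-3q)\ge0$.

Suppose now that $p\le1/3$. Put $u=1-2p$ and $v=1-2q$, so that $1/3\le u\le v$. Since $pv-qu=p-q$,
\[
\frac{p^2}u+\frac{q^2}v-\frac{4pq}{u+v}=\frac{(p-q)^2(1+uv)}{uv(u+v)}.
\]
Using \eqref{e:c} and $p-q=(v-u)/2$, we obtain
\[
2c-\varphi(p)-\varphi(q)\ge p-q-\frac{(p-q)^2(1+uv)}{uv(u+v)}=(p-q)\,\frac{uv(3u+v)+u-v}{2uv(u+v)}.
\]
The last numerator increases with $u$, and at $u=1/3$ it equals $(1-v)^2/3\ge0$.
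\end{proof}

\subsection{Proof of Theorem \ref{t:weighted}, first part}\label{s:first}

We keep the notation of Section \ref{s:edge}, and recall that $W=\sum_{xy\in E}2c_{xy}$.

\begin{proof}[Proof of Theorem \ref{t:weighted}(i)]
\emph{Step 1: Average degree at most $d\le4$.}
We have $\varphi(z)\ge\frac52z-\frac14$ on $[0,1/2]$. Indeed, $2z$ satisfies this bound there, and
\[
\varphi_0(z)-\Big(\frac52z-\frac14\Big)=\frac{(1-4z)^2}{4(1-2z)}\ge0 .
\]
Summing \eqref{e:edge1} over all edges and using \eqref{e:sum}, we get
\[
W\ge\frac52(n-|S|)-\frac{|E|}2\ge\frac{10-d}4\,n-\frac52|S| .
\]

\emph{Step 2: Average degree at most $d$, where $d\ge4$.}
Let $\bar K(j)=2-(j-1)/6$ on $[1,5]$, and $\bar K=K$ on $[4,\infty)$. The two definitions agree on $[4,5]$, and $\bar K$ is convex and decreasing. We claim that
\begin{equation}\label{e:vertex}
\sum_{i=1}^j\varphi(z_i)\ge\bar K(j)\qquad\text{whenever }z_i\ge0\text{ and }\sum_{i=1}^jz_i=1 .
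\end{equation}

If $j\ge5$, the tangent to $\varphi_0$ at $1/j$ has slope at most $\varphi_0'(1/5)=17/9<2$. It lies below $\varphi$ on $[0,1/3]$ by convexity, and hence on all of $[0,1]$. So the sum is at least $j\varphi_0(1/j)=\kappa_j$.

If $j\le4$ and all $z_i\le1/3$, then $j\in\{3,4\}$, and by Jensen's inequality the sum is at least $\kappa_j\ge\bar K(j)$. In the remaining case one term equals $2z_i$. For the other $j-1$ terms we use $\varphi(z)\ge2z-1/6$, which holds because, with $u=1-2z$,
\[
\varphi_0(z)-2z=\frac1{4u}+\frac{3u}4-1\ge\frac{\sqrt3}2-1>-\frac16 .
\]
This proves \eqref{e:vertex}.

Now \eqref{e:edge2}, \eqref{e:sum}, \eqref{e:vertex} and Jensen's inequality give
\[
W\ge\sum_{x\notin S}\sum_{y\sim x}\varphi(p_{xy})\ge\sum_{x\in V}\bar K(\deg x)-2|S|\ge K(d)\,n-2|S| .
\]

\emph{Step 3: Maximal degree at most $3$.}
Here we need the values $r_x$ themselves, and not only the bound $r_x\le1$. For adjacent $x,y$ define $w_{xy}=0$ if $x\in S$, and otherwise
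\[
w_{xy}=\Big(3+\frac2{r_x}\Big)p_{xy}-\frac13\Big(1+\frac2{r_x}\Big).
\]
By \eqref{e:sum} and the degree bound, $\sum_{y\sim x}w_{xy}\ge2$ for every $x\notin S$.

We show that $w_{xy}+w_{yx}\le2c$ when $x,y\notin S$. Put $\alpha=r_x+r_y\le2$ and $\beta=1/r_x+1/r_y$. Substituting $p=cr_x-m$ and $q=cr_y-m$, we find
\[
w_{xy}+w_{yx}-2c=c(2+3\alpha)-Y,\qquad Y:=\frac43(4+\beta)m+\frac23(1+\beta)(m+1).
\]
By the inequality of arithmetic and geometric means and Lemma \ref{l:schur},
\[
Y^2\ge\frac{32}9c^2r_xr_y(4+\beta)(1+\beta)=\frac{32}9c^2\Big(\alpha^2+5\alpha+4+\frac{(r_x-r_y)^2(1-r_xr_y)}{r_xr_y}\Big).
\]
The last fraction is non-negative, and
\[
32(\alpha^2+5\alpha+4)-9(2+3\alpha)^2=(2-\alpha)(49\alpha+46)\ge0 .
\]
So $Y\ge c(2+3\alpha)$, as required.

If $x\notin S$ and $y\in S$, then $p=cr_x\le1$, and so $w_{xy}\le2c+3$. There are at most $3|S|$ such edges. Summing over all edges gives $2(n-|S|)\le W+9|S|$, that is, $W\ge2n-11|S|$.
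\end{proof}

\subsection{Networks with short hitting times}\label{s:upper}

Our upper bounds rest on Matthews' inequality \cite{M88},
\begin{equation}\label{e:matthews}
\tcov\le(1+\log n)\max_{x,y}\E_xT_y,
\end{equation}
where $T_y$ is the hitting time of $y$. Let $P_t$ be the transition kernel of the walk with jump rate one. With $f$ ranging over non-constant functions, put
\[
\Gamma(y)=\sup_f\frac{(f_y-\pi(f))^2}{\En(f)},\qquad\lambda=\inf_f\frac{\En(f)}{\sum_xc_x(f_x-\pi(f))^2}.
\]
Thus $\lambda$ is the spectral gap. Expansion in eigenfunctions gives
\begin{equation}\label{e:Gamma}
W\Gamma(y)=\int_0^\infty\Big(\frac{P_t(y,y)}{\pi(y)}-1\Big)dt,\qquad 1-\frac{P_t(x,y)}{\pi(y)}\le\min\Big\{1,\frac{\e^{-\lambda t}}{\min\pi}\Big\}.
\end{equation}
We also have $\pi(y)\E_xT_y=\int_0^\infty(P_t(y,y)-P_t(x,y))\,dt$, see \cite[Section 2.2]{AF}. Therefore
\begin{equation}\label{e:hit}
\E_xT_y\le W\Gamma(y)+\frac{1+\log(1/\min\pi)}{\lambda}.
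\end{equation}

\begin{lemma}\label{l:regular}
Fix $k\ge3$. For all large $N$ with $kN$ even there is a $k$-regular graph $H_{k,N}$ on $N$ vertices such that, with unit conductances, $\lambda\ge1/C$ and $\max_y\Gamma(y)\to\kappa_k/k$ as $N\to\infty$.
\end{lemma}

\begin{proof}
For each fixed $L$, a random $k$-regular graph has girth at least $L$ with probability bounded away from zero as $N\to\infty$ \cite{B80}. It has $\lambda\ge1/C$ with probability tending to one \cite{Fr08}. So we can choose graphs with $\lambda\ge1/C$ and girth tending to infinity.

For these graphs and fixed $t$, the probability $P_t(y,y)$ converges, uniformly in $y$, to the return probability on the $k$-regular tree. The integral of the latter over $t$ is $\kappa_k$. Also $0\le P_t(y,y)-1/N\le\e^{-t/C}$. By \eqref{e:Gamma} and dominated convergence, $k\Gamma(y)=\int_0^\infty(P_t(y,y)-1/N)\,dt\to\kappa_k$, uniformly in $y$.
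\end{proof}

\begin{lemma}\label{l:mixture}
For each real $d>2$ there are networks with $n$ vertices, $dn/2+O(\sqrt n)$ edges, and $\tcov\le(K(d)+o(1))n\log n$.
\end{lemma}

\begin{proof}
By the definition of $K$ we can write
\[
(d,K(d))=\alpha_0\,(2,2)+\sum_{i\ge1}\alpha_i\,(k_i,\kappa_{k_i})
\]
as a convex combination, where $\alpha_0\ge0$ and the sum has one or two terms, with $\alpha_i>0$ and integers $k_i\ge4$. Let $M=\lfloor\sqrt n\rfloor$. Choose integers $n_i=\alpha_in+O(\sqrt n)$ with sum $n$, such that $n_0>M$ and $n_i$ is even for $i\ge1$.

Piece $0$ of the network is a star with $n_0$ vertices and unit conductances. For $i\ge1$, piece $i$ is $H_{k_i,n_i}$ with conductance $\kappa_{k_i}/k_i$ on each edge. Join each regular piece to the leaves of the star by a matching of $M$ edges of unit conductance. The number of edges is as claimed, $W=K(d)n+O(\sqrt n)$, and $\min\pi\ge1/(Cn)$.

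Given a function $f$, let $\bar f_0$ be its value at the center of the star, and for $i\ge1$ let $\bar f_i$ be its average over piece $i$. For $y$ in piece $i$,
\begin{equation}\label{e:pieces}
(f_y-\bar f_i)^2\le(1+o(1))\En(f),\qquad\sum_{x\text{ in piece }i}c_x(f_x-\bar f_i)^2\le C\En(f).
\end{equation}
For the star this is immediate. For the regular pieces it follows from Lemma \ref{l:regular} and our choice of conductances.

For a matching edge $xy$ from the star to piece $i$,
\[
(\bar f_0-\bar f_i)^2\le3(\bar f_0-f_x)^2+3(f_x-f_y)^2+3(f_y-\bar f_i)^2 .
\]
Summing over the matching gives $M(\bar f_0-\bar f_i)^2\le C\En(f)$. Together with \eqref{e:pieces}, this yields $\sum_xc_x(f_x-\bar f_0)^2\le C\sqrt n\,\En(f)$. Consequently $\lambda\ge1/(C\sqrt n)$, and $(\pi(f)-\bar f_i)^2\le Cn^{-1/2}\En(f)$ for every $i$. By \eqref{e:pieces} again, $\max_y\Gamma(y)\le1+o(1)$. The lemma now follows from \eqref{e:hit} and \eqref{e:matthews}.
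\end{proof}

\subsection{Proof of Theorem \ref{t:weighted}, second part, and of Theorems \ref{t:degree} and \ref{t:edges}}\label{s:second}

Taking $s=\log n-5\log\log n$ in Theorem \ref{t:main}, we see that under Assumption \ref{as:main}, for $n$ larger than an absolute constant,
\begin{equation}\label{e:final}
\pp_\pi\big(\tc\le\kappa n(\log n-5\log\log n)\big)\le2n\,\e^{-(\log n)^2}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{t:weighted}(ii)]
The lower bound follows from part (i), \eqref{e:final} and $\tcov\ge\E_\pi\tc$. For $d=2$ the upper bound is given by \eqref{e:matthews} for the star, in which all mean hitting times are at most $2n$. For $d>2$, apply Lemma \ref{l:mixture} with some $d'\in(2,d)$ in place of $d$. For large $n$ the resulting network has at most $dn/2$ edges. Now let $d'\uparrow d$, and use the continuity of $K$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:degree}]
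By Theorem \ref{t:weighted}(i), Assumption \ref{as:main} holds with $\kappa=\kappa_d$. For simple random walk $\pi(x)\ge n^{-2}$, and so $\pp_x\le n^2\pp_\pi$. By \eqref{e:final}, the probability in question is at most $2n^3\e^{-(\log n)^2}$, which suffices for large $n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:edges}]
The upper bound for integers $d\ge3$ is attained by $H_{d,n}$, by Lemma \ref{l:regular}, \eqref{e:hit} and \eqref{e:matthews}. For $d\in[2,3]$ it is attained by the star. For $d\ge4$ the lower bound follows from Theorem \ref{t:degree}. It remains to show that $\tcov(G)\ge(2-o(1))n\log n$ when $|E|\le3n/2$.

Let $k=\lfloor n/\log n\rfloor$. Pick any vertex $v_0$, and for $1\le i\le k$ let $v_i$ maximize the resistance to $\{v_0,\ldots,v_{i-1}\}$. Put $S=\{v_0,\ldots,v_k\}$ and $\rho=\max_xR(x,S)$. The resistance to a set decreases as the set grows, so Lemma \ref{l:sequence} applies and gives
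\[
\tcov(G)\ge(1-o(1))\,2|E|\rho\log n .
\]

If we give every edge conductance $\rho$, all resistances to $S$ are at most $1$, and Section \ref{s:edge} applies. By \eqref{e:sum}, some edge has
\[
\frac{p+q}2\ge z:=\frac{n-|S|}{2|E|}\ge\frac13-o(1).
\]
So $\rho\ge\varphi(z)\ge(2-o(1))z$ by \eqref{e:edge1}. Hence $2|E|\rho\ge(2-o(1))n$, which completes the proof.
\end{proof}

\begin{remark}\label{r:cycles}
Lemma \ref{l:sequence} also shows that optimal regular graphs have few short cycles. Fix $d\ge3$ and let $G$ be $d$-regular. Lifting the walk to the $d$-regular tree shows that $\pp_x(X_j=x)$ is at least the corresponding probability on the tree. If $S$ is at distance greater than $r$ from $x$, then $d\,R(x,S)\ge\sum_{j\le r}\pp_x(X_j=x)$. Applying Lemma \ref{l:sequence} to a maximal set of vertices at mutual distance greater than $r$, and then letting $r\to\infty$, gives a direct proof that $\tcov\ge(\kappa_d-o(1))n\log n$.

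Now suppose that $N$ vertices lie on cycles of length at most $L$. At each of them, some return probability with $j\le L$ exceeds that of the tree by at least $d^{-L}$. For large $r=r(d,L)$ the sum above is then at least $\kappa_d+d^{-L}/2$. At least $N/d^{r+1}$ of these vertices can be chosen at mutual distance greater than $r$. Therefore, as $N\to\infty$,
\[
\tcov\ge\big(\kappa_d+\tfrac12d^{-L}-o(1)\big)\,n\log N .
\]
So along any sequence of $d$-regular graphs with $\tcov=(\kappa_d+o(1))n\log n$, we eventually have $N\le n^{1-\delta}$, where $\delta=\delta(d,L)>0$.
\end{remark}

\small
\begin{thebibliography}{BGM13}

\bibitem[A89]{A89} D. Aldous. Lower bounds for covering times for reversible Markov chains and random walks on graphs. \emph{J. Theoret. Probab.} 2, 1989.

\bibitem[AF]{AF} D. Aldous and J. Fill. \emph{Reversible Markov chains and random walks on graphs}. Unfinished monograph, 2002, recompiled 2014.

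\bibitem[BGM13]{BGM13} I. Benjamini, O. Gurel-Gurevich and B. Morris. Linear cover time is exponentially unlikely. \emph{Probab. Theory Related Fields} 155, 2013.

\bibitem[B80]{B80} B. Bollob\'as. A probabilistic proof of an asymptotic formula for the number of labelled regular graphs. \emph{European J. Combin.} 1, 1980.

\bibitem[BDZ95]{BDZ95} E. Bolthausen, J.-D. Deuschel and O. Zeitouni. Entropic repulsion of the lattice free field. \emph{Comm. Math. Phys.} 170, 1995.

\bibitem[BW90]{BW90} G. Brightwell and P. Winkler. Extremal cover times for random walks on trees. \emph{J. Graph Theory} 14, 1990.

\bibitem[CF05]{CF05} C. Cooper and A. Frieze. The cover time of random regular graphs. \emph{SIAM J. Discrete Math.} 18, 2005.

\bibitem[DF18]{DF18} R. David and U. Feige. Random walks with the minimum degree local rule have $O(n^2)$ cover time. \emph{SIAM J. Comput.} 47, 2018.

\bibitem[D14]{D14} J. Ding. Asymptotics of cover times via Gaussian free fields: bounded-degree graphs and general trees. \emph{Ann. Probab.} 42, 2014.

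\bibitem[DLP12]{DLP12} J. Ding, J. R. Lee and Y. Peres. Cover times, blanket times, and majorizing measures. \emph{Ann. of Math.} 175, 2012.

\bibitem[DK21]{DK21} Q. Dubroff and J. Kahn. Linear cover time is exponentially unlikely. arXiv:2109.01237.

\bibitem[F95]{F95} U. Feige. A tight lower bound on the cover time for random walks on graphs. \emph{Random Structures Algorithms} 6, 1995.

\bibitem[Fr08]{Fr08} J. Friedman. A proof of Alon's second eigenvalue conjecture and related problems. \emph{Mem. Amer. Math. Soc.} 195, 2008.

\bibitem[HK26]{HK26} L. Hartung and A. Klippel. Second-order cover time of random regular graphs. arXiv:2610.26363.

\bibitem[JW22]{JW22} J. R. Johnson and M. Walters. Optimal resistor networks. arXiv:2206.08095.

\bibitem[JS00]{JS00} J. Jonasson and O. Schramm. On the cover time of planar graphs. \emph{Electron. Commun. Probab.} 5, 2000.

\bibitem[L16]{L16} T. Lupu. From loop clusters and random interlacements to the free field. \emph{Ann. Probab.} 44, 2016.

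\bibitem[M88]{M88} P. Matthews. Covering problems for Markov chains. \emph{Ann. Probab.} 16, 1988.

\bibitem[RT12]{RT12} P. Raghavendra and N. Tan. Approximating CSPs with global cardinality constraints using SDP hierarchies. \emph{Proc. SODA}, 2012.

\bibitem[RSS20]{RSS20} N. Rivera, T. Sauerwald and J. Sylvester. Multiple random walks on graphs: mixing few to cover many. arXiv:2011.07893.

\bibitem[ST18]{ST18} N. Srivastava and L. Trevisan. An Alon--Boppana type bound for weighted graphs and lowerbounds for spectral sparsification. \emph{Proc. SODA}, 2018.

\bibitem[Z18]{Z18} A. Zhai. Exponential concentration of cover times. \emph{Electron. J. Probab.} 23, 2018. arXiv:1407.7617.

\bibitem[Z89]{Z89} D. Zuckerman. Covering times of random walks on bounded degree trees and other graphs. \emph{J. Theoret. Probab.} 2, 1989.

\end{thebibliography}

\end{document}
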